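\documentclass[a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\opt}{opt}

\title{A Polynomial-Time Algorithm and a Matching Lower Bound\\ for Approximate Nash Equilibria in Bimatrix Cost Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How well can a Nash equilibrium of a bimatrix game be approximated in polynomial time? Two decades of work have left the algorithms and the lower bounds far apart. We determine the answer for multiplicative approximation in games with nonnegative costs: the threshold is exactly $2$. We give a deterministic algorithm, polynomial in the size of the game and in $\log(1/\delta)$, that finds a profile in which each player pays at most $2+\delta$ times the cost of a best response. Using the recent PCP theorem for PPAD, we show that no constant factor below $2$ is achievable, even in quasi-polynomial time, unless all of PPAD can be solved in subexponential time. Our algorithm also computes an additive $(\frac14+\delta)$-Nash equilibrium of every bimatrix game. This improves on the $\frac13+\delta$ of Deligkas, Fasoulakis and Markakis and on the $0.30954+\delta$ of Li and Li.
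\end{abstract}

\section{Introduction}

Finding a Nash equilibrium of a bimatrix game is PPAD-complete~\cite{DGP,CDT}. The question that this leaves is how close to an equilibrium an efficient algorithm can get. A complete answer would consist of a guarantee and a matching hardness result.

Most work concerns \emph{additive} approximation. Payoffs lie in $[0,1]$, and in an $\eps$-Nash equilibrium ($\eps$-NE) no deviation gains more than $\eps$. Polynomial-time algorithms reached $3/4$~\cite{KPS}, $1/2$~\cite{DMP09}, $0.382$~\cite{DMP07}, $0.364$~\cite{BBM}, and then $0.3393+\delta$ with the descent method of Tsaknakis and Spirakis~\cite{TS}. Deligkas, Fasoulakis and Markakis~\cite{DFM} refined that method to obtain $\frac13+\delta$, and Li and Li~\cite{LL} recently brought it to about $0.30954+\delta$. In the other direction, every constant $\eps$ is achievable in quasi-polynomial time~\cite{LMM}, and Rubinstein~\cite{Rub16} showed that this is necessary for some tiny constant, under the exponential-time hypothesis for PPAD. The distance between the two sides is the problem left open in~\cite{DFM}.

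When players minimize nonnegative costs, such as delays or prices, the customary notion is \emph{multiplicative}. In an \emph{$\alpha$-equilibrium}, each player pays at most $\alpha$ times what she would pay after her best deviation. This is the notion used, for example, in congestion games~\cite{CS,SV}. It needs no normalization, and it remains meaningful when the equilibrium costs are far below the largest entry of the game. For the same reason, a constant additive guarantee does not imply any finite factor.

\paragraph*{Our contribution.}
We settle the multiplicative question for general bimatrix cost games.

\begin{theorem}\label{thm:alg}
For every bimatrix game with nonnegative rational costs and every $\delta\in(0,1]$, a $(2+\delta)$-equilibrium can be computed deterministically in time polynomial in the size of the game and in $\log(1/\delta)$.
\end{theorem}

\begin{theorem}\label{thm:hard}
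Fix $\delta\in(0,1]$. If $(2-\delta)$-equilibria of bimatrix cost games can be computed in quasi-polynomial time, then every problem in PPAD can be solved on inputs of length $N$ in time $2^{O(N^\beta)}$, for every $\beta>0$.
\end{theorem}

Theorem~\ref{thm:hard} combines an unconditional reduction, Theorem~\ref{thm:red}, with the PCP theorem for PPAD from the recent preprint~\cite{PCP}. Its conclusion would contradict the subexponential hardness of Learning with Errors~\cite{JKKZ}. No exponential-time hypothesis is needed. To our knowledge, this is the first nontrivial guarantee for finding an approximate equilibrium of a general bimatrix game, with no side constraints, that is matched by a lower bound.

The same algorithm improves the additive guarantee as well. We do not claim that this second bound is optimal.

\begin{theorem}\label{thm:add}
For every bimatrix game with rational payoffs in $[0,1]$ and every $\delta\in(0,1]$, a $(\frac14+\delta)$-NE can be computed deterministically in time polynomial in the size of the game and in $\log(1/\delta)$.
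\end{theorem}

The main ideas are the following.
\begin{itemize}
\item The algorithm uses no descent. It builds a mixed strategy in layers and discards a pure strategy once its accumulated cost reaches a threshold. Each layer solves a zero-sum game, which ensures that it suffers no more from later layers than they suffer from it. The threshold bounds one of these two amounts, so the total is within a factor $2$.
\item The lower bound rests on the fact that two independent samples of a random variable have expected squared distance \emph{twice} its variance. Under quadratic costs, a player can therefore halve her cost by moving to the mean. We add a small drift that encodes a fixed-point problem, and a mechanism that forces the players to cover almost all of that problem. Both cost an arbitrarily small part of the factor $2$.
\end{itemize}

\paragraph*{Further related work.}
Multiplicative approximation in bimatrix games has mostly been studied for payoffs, which is a different problem. For nonnegative payoffs, each player can be given half of her best-response payoff~\cite{FNS}. Daskalakis~\cite{Das} and Rubinstein~\cite{Rub18} proved PPAD-hardness for well-supported versions. Babichenko, Papadimitriou and Rubinstein~\cite{BPR} conjectured the PCP theorem for PPAD, and derived from it hardness for a small relative error without the well-supported requirement. A tight additive threshold of $1/2$ is known when near-optimal welfare is also required, assuming that planted clique is hard~\cite{ABC}. For symmetric equilibria of symmetric games, an additive guarantee below $1/3$ appears in~\cite{SJF}.

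Several of our ingredients have precedents. Charging a pair to one of its two orientations is familiar from fractional local ratio~\cite{BHNSS}. Alternating stable lotteries with elimination is used for committee selection in~\cite{JMW}. Symmetrizing a game by playing pairs of strategies goes back to~\cite{BvN}. Imitation games encode fixed points in~\cite{MT}, and do so with quadratic costs in~\cite{Bab,Rub16}. Our tests are a recursive variant of the hide-and-seek game of Alth\"ofer~\cite{Alt}, which is also used in~\cite{BPR}.

\section{Preliminaries}

Write $[n]=\{1,\dots,n\}$, and let $e_i$ be the $i$-th unit vector. For a matrix $A$ and vectors $\x,\y$, let $A(\x,\y)=\x^TA\y$. A \emph{bimatrix cost game} is a pair $(R,C)$ of nonnegative $n\times n$ matrices. Rectangular games can be made square by duplicating strategies. At a mixed profile $(\x,\y)$, the row player pays $R(\x,\y)$ and the column player pays $C(\x,\y)$. Their best-response costs are
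\[
\opt_r(\y)=\min_i R(e_i,\y),\qquad \opt_c(\x)=\min_j C(\x,e_j).
\]
The profile is an \emph{$\alpha$-equilibrium} if
\[
R(\x,\y)\le\alpha\cdot\opt_r(\y)\quad\text{and}\quad C(\x,\y)\le\alpha\cdot\opt_c(\x).
\]
Scaling does not affect this definition, so we may assume that the costs lie in $[0,1]$ whenever convenient. A game with \emph{payoffs} in $[0,1]$ becomes a cost game when each entry is subtracted from $1$. Its $\eps$-NE are then the profiles with $R(\x,\y)\le\opt_r(\y)+\eps$ and $C(\x,\y)\le\opt_c(\x)+\eps$.

Norms without a subscript are Euclidean. For a random vector $b$, we write $\Var b=\E\|b-\E b\|^2$. If $b$ and $b'$ are independent, then
\begin{equation}\label{eq:var}
\E\|b-b'\|^2=\Var b+\Var b'+\|\E b-\E b'\|^2 .
\end{equation}

\section{The algorithm}

Both algorithmic results follow from one statement.

\begin{theorem}\label{thm:general}
Given rational costs $R,C\in[0,1]^{n\times n}$, a rational $t\in[0,1]$ and $\xi\in(0,1]$, one can compute, in time polynomial in the input size and in $\log(1/\xi)$, a profile with
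\[
R(\x,\y)\le 2(1-t)\opt_r(\y)+t^2+\xi,\qquad
C(\x,\y)\le 2(1-t)\opt_c(\x)+t^2+\xi .
\]
\end{theorem}

The choice $t=\frac12$ is Theorem~\ref{thm:add}. The algorithm has two phases. The \emph{Elimination phase} achieves any prescribed weighted average of the two inequalities. The \emph{Balancing phase} finds weights for which both hold. For Theorem~\ref{thm:alg}, we take $t=0$ and remove the term $\xi$ by rounding.

\subsection{The Elimination phase}

Let $A\in[\zeta,1]^{N\times N}$ with $\zeta>0$, and let $S\subseteq[N]$ be nonempty. A distribution $\w$ on $S$ is \emph{$\beta$-stable} if
\[
A(\w,e_b)\le A(e_b,\w)+\beta\qquad\text{for all } b\in S.
\]
The zero-sum game $A-A^T$ restricted to $S$ is skew-symmetric, so its value is $0$. Hence a $0$-stable distribution exists and can be found by linear programming.

\begin{tcolorbox}[title={Elimination Phase}]
{\bf Input:} $A\in[\zeta,1]^{N\times N}$, and a routine giving a $\beta$-stable $\w_S$ for each nonempty $S$.\\
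{\bf 1.} Set $\Z=0$. The \emph{load} of $b\in[N]$ is $A(e_b,\Z)$.\\
{\bf 2.} Let $S$ be the set of strategies with load below $1$. If $S=\emptyset$, return $\z=\Z/\|\Z\|_1$.\\
{\bf 3.} Add $\tau\w_S$ to $\Z$, where $\tau$ is the least number for which some $b\in S$ reaches load $1$. Go to Step 2.
\end{tcolorbox}

There are at most $N$ iterations. We view them as a continuous process. At time $s$ the current set is $S(s)$, and $\Z(s)$ grows with velocity $\w(s)=\w_{S(s)}$, so that $\|\Z(s)\|_1=s$. Every load grows at a rate in $[\zeta,1]$. The process therefore stops at a time $\Theta\in[1,1/\zeta]$.

\begin{lemma}\label{lem:elim}
Let $a=\min_b A(e_b,\z)$. Then $A(\z,\z)\le 2a-a^2+\beta/2$.
\end{lemma}

\begin{proof}
At time $\Theta$ the smallest load is exactly $1$, so $a=1/\Theta$. If $s<s'$, then $\w(s')$ is supported on $S(s)$. Stability gives
\[
A(\w(s),\w(s'))\le A(\w(s'),\w(s))+\beta .
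\]
Every strategy in the support of $\w(s')$ has load at most $\min\{s',1\}$ at time $s'$. Therefore
\begin{align*}
\Theta^2A(\z,\z)&=\iint_{s<s'}\big[A(\w(s),\w(s'))+A(\w(s'),\w(s))\big]\,ds\,ds'\\
&\le 2\int_0^\Theta A(\w(s'),\Z(s'))\,ds'+\frac{\beta\Theta^2}{2}
\;\le\;2\Theta-1+\frac{\beta\Theta^2}{2}.\qedhere
\end{align*}
\end{proof}

\subsection{The Balancing phase}

Let $\zeta=1/\lceil4/\xi\rceil$. Put $R'_{ij}=\zeta+(1-\zeta)R_{ij}$ and $C'_{ij}=\zeta+(1-\zeta)C_{ij}$. This raises each cost by at most $\zeta$. Let $N=n^2$, and for $\lambda\in[0,1]$ define a matrix indexed by pairs of strategies:
\[
(A_\lambda)_{(i,j),(i',j')}=(1-\lambda)R'_{ij'}+\lambda C'_{i'j}.
\]
If $\z$ is a distribution on pairs with marginals $\x$ and $\y$, then
\begin{equation}\label{eq:pairs}
\begin{aligned}
A_\lambda(\z,\z)&\ge(1-\lambda)R(\x,\y)+\lambda C(\x,\y),\\
\min_b A_\lambda(e_b,\z)&\le(1-\lambda)\opt_r(\y)+\lambda\opt_c(\x)+\zeta .
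\end{aligned}
\end{equation}

We make the stable distributions depend continuously on $\lambda$. Fix a deterministic polynomial-time LP solver. When $\lambda$ is a multiple of $\zeta$, let $\w_{S,\lambda}$ be the $0$-stable distribution that it returns for $A_\lambda$ and $S$. Between consecutive multiples, interpolate linearly. These distributions are computed only when needed. The entries of $A_\lambda$ are $1$-Lipschitz in $\lambda$, so $\w_{S,\lambda}$ is $2\zeta$-stable for $A_\lambda$. Moreover,
\begin{equation}\label{eq:wlip}
\|\w_{S,\lambda}-\w_{S,\lambda'}\|_1\le 2|\lambda-\lambda'|/\zeta .
\end{equation}

Let $\z_\lambda$ be the resulting output of the Elimination phase, with marginals $\x_\lambda,\y_\lambda$. Define the two \emph{excesses}
\begin{align*}
F_r(\lambda)&=R(\x_\lambda,\y_\lambda)-2(1-t)\opt_r(\y_\lambda)-t^2,\\
F_c(\lambda)&=C(\x_\lambda,\y_\lambda)-2(1-t)\opt_c(\x_\lambda)-t^2 .
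\end{align*}
Since $2a-a^2\le2(1-t)a+t^2$, Lemma~\ref{lem:elim} and~\eqref{eq:pairs} give
\begin{equation}\label{eq:avg}
(1-\lambda)F_r(\lambda)+\lambda F_c(\lambda)\le3\zeta .
\end{equation}

The order of elimination changes with $\lambda$. The output is nevertheless Lipschitz, with a constant that has polynomially many bits.

\begin{lemma}\label{lem:lip}
It holds that $\|\z_\lambda-\z_{\lambda'}\|_1\le(3/\zeta)^{N+2}|\lambda-\lambda'|$.
\end{lemma}

\begin{proof}
Let $h=|\lambda-\lambda'|$, and mark the second process with primes. Continue each process with velocity zero after it stops. Let $s_b$ and $s'_b$ be the times at which strategy $b$ is eliminated, and let $d_b=|s_b-s'_b|$. Number the strategies in nondecreasing order of $\min\{s_b,s'_b\}$, and put
\[
E_b=2h/\zeta^2+d_1+\dots+d_b .
\]

Fix $b$, and let $s=\min\{s_b,s'_b\}\le1/\zeta$. Before time $s$, the sets $S$ and $S'$ differ for a total time of at most $d_1+\dots+d_{b-1}$. At all other times~\eqref{eq:wlip} applies. Hence
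\[
\|\Z(s)-\Z'(s)\|_1\le2(d_1+\dots+d_{b-1})+2h/\zeta^2 .
\]
The two loads of $b$ at time $s$ differ by at most this amount plus $h/\zeta$, and thus by at most $2E_{b-1}$. One of them equals $1$, and the other grows at rate at least $\zeta$ until it reaches $1$. So $d_b\le2E_{b-1}/\zeta$, which gives $E_b\le(3/\zeta)E_{b-1}$.

By the same estimate, the final vectors $\Z,\Z'$ are within $2E_N$ in $\ell_1$. Both have mass at least $1$, so their normalizations are within $4E_N\le8h\zeta^{-2}(3/\zeta)^N$.
\end{proof}

\begin{tcolorbox}[title={Balancing Phase}]
{\bf 1.} Set $\lambda_0=0$ and $\lambda_1=1$.\\
{\bf 2.} While $\lambda_1-\lambda_0>\frac{\zeta}{4}(\zeta/3)^{N+2}$, run the Elimination phase at $\lambda=(\lambda_0+\lambda_1)/2$. If $F_r(\lambda)\le3\zeta$, set $\lambda_0=\lambda$. Otherwise set $\lambda_1=\lambda$.\\
{\bf 3.} Return $(\x_{\lambda_0},\y_{\lambda_0})$.
\end{tcolorbox}

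\begin{proof}[Proof of Theorem~\ref{thm:general}]
By~\eqref{eq:avg}, the inequalities $F_r(\lambda_0)\le3\zeta$ and $F_c(\lambda_1)\le3\zeta$ hold initially and are maintained. The column excess is a $4$-Lipschitz function of $\z$ in the $\ell_1$ norm. At termination, Lemma~\ref{lem:lip} therefore gives $F_c(\lambda_0)\le4\zeta\le\xi$.

There are $O(N\log(1/\zeta))$ bisection steps. Each solves at most $2N$ linear programs, whose coefficients have polynomial length. Within one Elimination phase, choose a strategy eliminated in each iteration. The equations saying that its load equals $1$ at that moment form a nonsingular triangular system for the step lengths $\tau$. So these have polynomial length as well.
\end{proof}

\subsection{Removing the additive term}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
We may take $\delta$ to be a power of $\frac12$. Scale the costs into $[0,1]$, and let $\mu$ be the smallest positive entry. If there is none, every profile is an equilibrium. Define
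\[
s_1=\frac1{2n},\qquad s_{k+1}=\frac{\delta\mu s_k^2}{40n}\quad(k=1,2).
\]
Compute $(\x,\y)$ from Theorem~\ref{thm:general} with $t=0$ and $\xi=s_3$. The three intervals $[\mu s_k^2,\,20ns_k/\delta]$ are disjoint, so one of them contains neither $R(\x,\y)$ nor $C(\x,\y)$. Let $s$ be the corresponding $s_k$. Delete all probabilities smaller than $s$ and renormalize. Each strategy moves by at most $ns\le\frac12$ in total variation.

Consider the row player, and let $V=R(\x,\y)$ be her cost before rounding.
\begin{itemize}
\item If $V<\mu s^2$, then $R_{ij}=0$ for all surviving $i$ and $j$. Her new cost is zero.
\item If $V>20ns/\delta$, her new cost is at most $V+2ns\le(1+\frac{\delta}{10})V$. Her new best-response cost is at least $\frac{V-s}{2}-ns\ge(1-\frac{3\delta}{20})\frac V2$. The ratio is at most $2+\delta$.
\end{itemize}
The same argument applies to the column player.
\end{proof}

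\section{The matching lower bound}

A \emph{generalized circuit} has wires with values in $[0,1]$, and gates with at most two input wires and one output wire. Cycles are allowed, and no two gates share an output. A gate is \emph{$\eps$-satisfied} under the following conditions.
\begin{itemize}
\item An arithmetic gate has an output within $\eps$ of its function. The functions are a constant, a copy, scaling by a rational in $[0,1]$, and addition or subtraction truncated to $[0,1]$.
\item A comparison gate with inputs $a,b$ outputs at least $1-\eps$ if $a<b-\eps$, and at most $\eps$ if $a>b+\eps$.
\item An \textsc{Or}, \textsc{And} or \textsc{Not} gate reads values at most $\eps$ as false and values at least $1-\eps$ as true. Its output must have the correct truth value whenever the true and false inputs determine it.
\end{itemize}
The problem $(\eps,\gamma)$-\textsc{Gcircuit} asks for an assignment that $\eps$-satisfies all but a $\gamma$ fraction of the gates.

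\begin{theorem}[PCP for PPAD, \cite{PCP}]\label{thm:pcp}
There are rational constants $\eps\in(0,\frac1{10})$ and $\gamma\in(0,1)$ for which $(\eps,\gamma)$-\textsc{Gcircuit} is PPAD-hard under deterministic polynomial-time reductions.
\end{theorem}

We prove the following.

\begin{theorem}\label{thm:red}
Fix rationals $\eps\in(0,\frac1{10})$ and $\gamma,\delta,\theta\in(0,1]$. From a generalized circuit with $m$ gates one can construct a bimatrix cost game with $2^{O(m^\theta)}$ strategies, such that every $(2-\delta)$-equilibrium yields a solution of $(\eps,\gamma)$-\textsc{Gcircuit}. Construction and decoding take time polynomial in $2^{m^\theta}$ and in the length of their inputs.
\end{theorem}

This implies Theorem~\ref{thm:hard}. An algorithm that takes time $2^{(\log s)^c}$ on games of size $s$ would solve circuits of size $M$ in time $2^{O(M^{c\theta})}$. Since $\theta$ is arbitrary, the polynomial blow-up in Theorem~\ref{thm:pcp} can be absorbed.

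\medskip
\noindent{\bf Intuition and Roadmap.}
For any profile that does not encode a solution, we exhibit one deviation for each player. The two deviation costs will add up to little more than half of the two current costs.

The game has three layers. In the \emph{value game} (Section~\ref{sec:value}), the players name locations in the circuit and values for them. Almost half of any noticeable cost there can be saved by deviating. The players could avoid this cost by ignoring most of the circuit, and the \emph{tree game} (Section~\ref{sec:tree}) prevents that. It charges a fee, which is waived for a player who catches her opponent choosing locations predictably. It checks one letter of a location's address at a time, which keeps the game small. Finally, a player who is caught pays a penalty, and the \emph{queue game} (Section~\ref{sec:queue}) lets her shed most of that penalty at almost no other expense.

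\medskip
\noindent{\bf Parameters.}
Let $\sigma=\delta/8$, and fix an even $D\ge4$ with $2/D<\theta$. Let $u$ be the least power of two with $u^{D/2}\ge m$. Put
\[
T=\lceil\log^2m\rceil,\quad K=T^4,\quad \rho=\frac1{8T},\quad k=\rho^{-D-1},\quad
\kappa=m^{-22D},\quad \eta=\frac{\kappa}{m},\quad \Lambda=\frac{m^{21D}}{\eta^2}.
\]
Constants in asymptotic notation may depend on $\eps,\gamma,\delta,\theta$. We assume throughout that $m$ is large, since bounded instances can be solved by enumeration. In particular, $u\le2m^{2/D}\le m$.

\medskip
\noindent{\bf Preparing the circuit.}
Each gate has an $L$-Lipschitz function into $[0,1]$, with $L=2/\eps$, such that any output within $\eps$ of the function $\eps$-satisfies the gate. This is clear for arithmetic gates. For the other four types, truncate to $[0,1]$ the functions
\[
\tfrac12+\tfrac{b-a}{2\eps},\qquad 3\max\{a,b\}-1,\qquad 3\min\{a,b\}-1,\qquad 2-3a .
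\]
As in~\cite{BPR}, we discard wires of large fan-out. Call a wire \emph{frozen} if it feeds more than $4/\gamma$ gates or is the output of no gate, and substitute $0$ wherever it is read. At most $\gamma m/2$ gates have a frozen output.

Give each gate $g\in[m]$ a variable $p_g$ for its output. Its function is now $f_g(p)$, which depends only on the variables in a set $I(g)$ with $g\in I(g)$ and $|I(g)|\le3$. Each variable lies in $O(1)$ of these sets. Say that $g$ \emph{fails} at $p\in[0,1]^m$ if $|p_g-f_g(p)|>\eps/2$. It suffices to find $p$ with at most $\gamma m/2$ failing gates. Indeed, rounding such a $p$ to a fine constant grid and setting the frozen wires to $0$ solves the circuit.

\subsection{The value game}\label{sec:value}

The row player has a \emph{site} for each $g\in[m]$, which \emph{owns} coordinates $q_{g,v}$ for $v\in I(g)$. The column player has a site for each $v\in[m]$, which owns the coordinate $p_v$. The intended equations are
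\[
q_{g,v}=p_v,\qquad p_g=f_g(q_g).
\]
So each coordinate $s$ should equal an $L$-Lipschitz function $\phi_s$ of the vector owned by a single site of the other player. We call that site the \emph{partner} of $s$.

A \emph{record} consists of a site and the following numbers in $[0,1]$, all multiples of $\kappa\eta^2$:
\begin{itemize}
\item for each coordinate that the site owns, its value and a guess of its partner's vector;
\item for each coordinate whose partner is this site, a guess of that coordinate's value.
\end{itemize}
Guesses belonging to different coordinates are separate entries. A record has $O(\log m)$ bits.

\begin{tcolorbox}[title={Value Game}]
Each player picks a record. Consider each coordinate $s$ whose owner and partner are the two chosen sites. Let $a$ be the value of $s$ and $\hat a$ the partner's guess of it. Let $b$ be the partner's vector and $\hat b$ the owner's guess of it. Put $\psi=(1-\eta)\hat a+\eta\phi_s(b)$.
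\[
\text{The owner pays }(a-\psi)^2+\kappa\|b-\hat b\|^2.\qquad
\text{The partner pays }(a-\hat a)^2+\kappa\|b-\hat b\|^2.
\]
\end{tcolorbox}

Denote the two players' costs by $V_r$ and $V_c$. Given distributions $X,Y$ on their records, let $V=V_r(X,Y)+V_c(X,Y)$. The \emph{decoded assignment} $p$ gives each $p_v$ its mean under $Y$ conditional on site $v$, or $0$ if that site has probability zero.

\begin{lemma}\label{lem:value}
For all $X,Y$, the following hold.
\begin{enumerate}
\item[(a)] One can choose a \emph{recentred} record at each site so that, if $X^*,Y^*$ replace every record by the recentred one at its site, then
\[
2\big(V_r(X^*,Y)+V_c(X,Y^*)\big)\le(1+\sigma)V+O(\kappa\eta^2).
\]
\item[(b)] Suppose that $g$ fails at the decoded assignment. If row site $g$ and all column sites in $I(g)$ each have probability at least $\pi>0$, then $V=\Omega(\pi^2\eta^2)$.
\end{enumerate}
\end{lemma}

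\begin{proof}
Let $\pi_s$ be the probability that the owner and the partner of $s$ are both chosen. Then $\sum_s\pi_s\le2$, since a pair of sites is charged for at most two coordinates. Fix $s$ with $\pi_s>0$, and condition on these two sites. The pairs $(a,\hat b)$ and $(\hat a,b)$ are independent. By~\eqref{eq:var}, the two payments for $s$ have expected sum
\begin{align*}
U_s={}&2\Var a+\Var\psi+\Var\hat a+(\E a-\E\psi)^2+(\E a-\E\hat a)^2\\
&+2\kappa\big(\Var b+\Var\hat b+\|\E b-\E\hat b\|^2\big),
\end{align*}
and $V=\sum_s\pi_sU_s$.

\smallskip
\emph{Part (a).} Set the guesses for $s$ to $\hat a^*=\E a$ and $\hat b^*=\E b$. Let the value $a^*$ be the point of $[\E a-\eta,\E a+\eta]$ closest to $\E\psi$; it lies in $[0,1]$. If $\pi_s=0$ but the owner of $s$ has positive probability, let $a^*$ be the conditional mean of $s$. Choose all remaining entries arbitrarily. For $\pi_s>0$, the partner's recentred vector $b^*$ then satisfies $\|b^*-\E b\|^2\le3\eta^2$.

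The two deviating players together pay, for coordinate $s$,
\[
U_s^*=\Var\psi+(a^*-\E\psi)^2+\Var a+\kappa\big(\Var b+\Var\hat b+\|b^*-\E\hat b\|^2\big).
\]
We compare $2U_s^*$ with $U_s$ through three estimates. First, $|\E\psi-\E\hat a|\le\eta$, so
\[
|a^*-\E\psi|=\max\{|\E a-\E\psi|-\eta,\,0\}\le\min\{|\E a-\E\psi|,\,|\E a-\E\hat a|\}.
\]
Second, by convexity of the variance and $\eta=\kappa/m$,
\[
\Var\psi\le(1-\eta)\Var\hat a+\eta L^2\Var b\le\Var\hat a+2\sigma\kappa\Var b .
\]
Third,
\[
\|b^*-\E\hat b\|^2\le(1+\sigma)\|\E b-\E\hat b\|^2+3(1+1/\sigma)\eta^2 .
\]
Together these give $2U_s^*\le(1+\sigma)U_s+O(\kappa\eta^2)$. Rounding the recentred records to the grid changes each payment by $O(\kappa\eta^2)$. Summing with weights $\pi_s$ proves (a).

\smallskip
\emph{Part (b).} We have $\eta(\E\phi_s(b)-\E a)=(\E\psi-\E a)-(1-\eta)(\E\hat a-\E a)$. Using $\eta^2L^2\le2\kappa$, we obtain
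\[
\eta\,|\phi_s(\E b)-\E a|\le|\E\psi-\E a|+|\E\hat a-\E a|+\eta L\sqrt{\Var b}\le3\sqrt{U_s}.
\]
For the coordinates $p_g$ and $q_{g,v}$, $v\in I(g)$, we have $U_s\le V/\pi^2$. So the conditional means satisfy their equations up to $3\sqrt V/(\pi\eta)$. As $f_g$ is $L$-Lipschitz,
\[
\eps/2<|p_g-f_g(p)|\le3(1+2L)\sqrt V/(\pi\eta).\qedhere
\]
\end{proof}

\subsection{The tree game}\label{sec:tree}

An \emph{address} is a word over $[u]$ of length at most $D$. It is \emph{full} if its length is $D$. We first assign gates to full addresses by pairwise independent sampling~\cite{CG}.

\begin{lemma}\label{lem:sampler}
One can compute a list $\Gamma(\omega)$ of $k$ gates for each full address $\omega$, so that every set of at least $2\rho m$ gates is disjoint from at most a $\rho^D$ fraction of the lists.
\end{lemma}

\begin{proof}
Let $\mathbb F$ be the field with $u^{D/2}\ge m$ elements, and identify the full addresses with $\mathbb F^2$. Fix distinct $t_1,\dots,t_k\in\mathbb F$, and a map $\iota:\mathbb F\to[m]$ under which each gate has at least $|\mathbb F|/(2m)$ preimages. Let $\Gamma(a,b)=(\iota(a+bt_i))_{i\le k}$. For a uniform address, the entries are pairwise independent, and each lies in the given set with probability at least $\rho$. By Chebyshev's inequality, all of them miss the set with probability at most $1/(k\rho)=\rho^D$.
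\end{proof}

A \emph{tree} is the complete $K$-ary tree of depth $D$ with the following data.
\begin{itemize}
\item Each non-root node has a \emph{letter} in $[u]$. Siblings may have equal letters. The address of a node is the word read along the path from the root to it.
\item Some non-root nodes are \emph{cut}. A node is \emph{active} if none of its ancestors is cut. Here and below, a node counts as its own ancestor.
\item Each internal node has two \emph{tests}, which are subsets of $[u]$.
\item Each leaf, active or not, has records. Let $\omega$ be its address. For every entry $g$ of $\Gamma(\omega)$, a leaf of the row player has a record at site $g$, and a leaf of the column player has a record at each site in $I(g)$.
\end{itemize}

A set $Q\subseteq[u]$ \emph{flags} an internal node if more than $(|Q|/u+\rho)K$ of its children, cut or not, have their letter in $Q$. A node \emph{catches} a node of the opponent if they have the same address and one of its tests flags that node.

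\begin{tcolorbox}[title={Tree Game}]
Each player picks a tree. A \emph{meeting} is a pair of active nodes, one in each tree, with the same address. A meeting at depth $\ell$ has \emph{fee} $m^{5\ell}$. The fee is \emph{waived} for a player if some ancestor of her node catches the corresponding ancestor of her opponent's node.

\smallskip
Let $M_r$ and $M_c$ be the total fees not waived for the two players. Let $V_r$ and $V_c$ be the expected costs in the value game between uniformly random records of the two trees. The players pay
\[
H_r=M_r+\Lambda V_r,\qquad H_c=M_c+\Lambda V_c .
\]
\end{tcolorbox}

Let $M$ be the total fee of all meetings, and let $H=2M+\Lambda(V_r+V_c)$ be the sum of the costs before waivers. The roots always meet, so
\begin{equation}\label{eq:M}
1\le M\le(D+1)K^{2D}m^{5D}\le m^{6D}.
\end{equation}

Fix distributions $X,Y$ on row and column trees in which \emph{every internal node has at most $K/4$ cut children}. From now on $M$ and $H$ denote expectations under $X,Y$. These distributions induce distributions on records, and hence a total value cost $V$ and a decoded assignment $p$. Let $X(\omega)$ and $Y(\omega)$ be the expected numbers of active nodes with address $\omega$. Then
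\[
M=\sum_\omega M_\omega,\qquad\text{where } M_\omega=m^{5|\omega|}X(\omega)Y(\omega).
\]
A full address $\omega$ is \emph{good} if $X(\omega)Y(\omega)\ge m^{-6D-1}$. Recursively, a shorter address $\omega$ is good if the set $G(\omega)=\{c\in[u]:\omega c\text{ is good}\}$ has more than $\rho u$ elements.

An \emph{edit} is a map on trees that keeps all letters and existing cuts, and cuts at most $2\rho K$ further children of each node. It may change the tests and the numbers in the records freely.

\begin{lemma}\label{lem:tree}
Suppose that the empty address is not good, or that more than $\gamma m/2$ gates fail at $p$. Then there is an edit for each player such that the edited distributions $X^*,Y^*$ satisfy
\[
2\big(H_r(X^*,Y)+H_c(X,Y^*)\big)\le(1+2\sigma)H .
\]
\end{lemma}

\begin{proof}
Both edits recentre all records as in Lemma~\ref{lem:value}(a). Write $M^*=M_r(X^*,Y)+M_c(X,Y^*)$. Since $\Lambda\kappa\eta^2=m^{-D}$, the left-hand side is at most
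\begin{equation}\label{eq:dev}
2M^*+(1+\sigma)\Lambda V+o(1).
\end{equation}
Let $M^*_\omega$ be the contribution of address $\omega$ to $M^*$. Edits activate no nodes, so $M^*_\omega\le2M_\omega$ always holds. We consider two cases.

\medskip
\noindent{\bf Case 1: the empty address is good.}
The edits change nothing else. More than a $\rho^D$ fraction of the full addresses are good, and more than $\gamma m/2\ge2\rho m$ gates fail. By Lemma~\ref{lem:sampler}, some failing gate $g$ lies in $\Gamma(\omega)$ for a good full address $\omega$.

Both $X(\omega)$ and $Y(\omega)$ are at most $K^D$, so both are at least $m^{-6D-1}/K^D$. A tree has at most $3kK^D$ records. Hence row site $g$ and each column site in $I(g)$ have probability at least
\[
\frac{m^{-6D-1}}{3kK^{2D}}\ge m^{-7D}.
\]
Lemma~\ref{lem:value}(b) gives $\Lambda V=\Omega(m^{7D})$, whereas $2M^*\le4m^{6D}$ by~\eqref{eq:M}. So~\eqref{eq:dev} is at most $(1+2\sigma)\Lambda V\le(1+2\sigma)H$.

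\medskip
\noindent{\bf Case 2: the empty address is not good.}
For each address $\omega$ that is not full, let
\[
Q_X(\omega)=\{c:X(\omega c)\ge X(\omega)/m^2\},\qquad
Q_Y(\omega)=\{c:Y(\omega c)\ge Y(\omega)/m^2\}.
\]
At each internal node with address $\omega$, the edits act as follows.
\begin{itemize}
\item The column player uses the tests $Q_X(\omega)$ and $G(\omega)$.
\item The row player uses $Q_Y(\omega)$ for both tests. If $\omega$ is not good and $G(\omega)$ does not flag her node, she also cuts all its children with letters in $G(\omega)$.
\end{itemize}
In the last situation $|G(\omega)|\le\rho u$, so at most $2\rho K$ children are cut. We bound $M^*_\omega$ for four kinds of addresses.

\smallskip
\noindent\emph{(i) $\omega$ is not full, and $Q_X(\omega)$ and $Q_Y(\omega)$ share a letter $c$.}
Then $M_{\omega c}\ge m^5m^{-4}M_\omega=mM_\omega$. Distinct $\omega$ give distinct $\omega c$, so these addresses contribute at most $2M/m$ to $M^*$ in total.

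\smallskip
\noindent\emph{(ii) $\omega$ is not full, and the two sets are disjoint.}
One of them has at most $u/2$ elements. Suppose it is $Q_X(\omega)$; the other case is symmetric. Take an active node with address $\omega$ in an unedited row tree, and suppose that $Q_X(\omega)$ does not flag it. At most $(\frac12+\rho)K$ of its children have letters in $Q_X(\omega)$, and at most $K/4$ are cut. It therefore has an active child with a letter outside $Q_X(\omega)$. The expected number of such nodes is at most
\[
\sum_{c\notin Q_X(\omega)}X(\omega c)\le\frac{uX(\omega)}{m^2}\le\frac{X(\omega)}{m}.
\]
All other meetings at $\omega$ are waived for the deviating column player. She pays at most $M_\omega/m$ there, and the deviating row player pays at most $M_\omega$. So $M^*_\omega\le(1+1/m)M_\omega$.

\smallskip
\noindent\emph{(iii) $\omega$ is full and not good.}
These addresses contribute at most $2u^Dm^{5D}m^{-6D-1}\le2/m$ in total.

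\smallskip
\noindent\emph{(iv) $\omega$ is full and good.}
Since the empty address is not good, $\omega$ has a good prefix $\omega'c$ such that $\omega'$ is not good. Take an active leaf with address $\omega$ in an unedited row tree, and consider its ancestor with address $\omega'$. If $G(\omega')$ flags this ancestor, then all meetings of the leaf are waived for the deviating column player. Otherwise, the row player's edit makes the leaf inactive. Each meeting is thus paid in at most one of the two deviations, and $M^*_\omega\le M_\omega$.

\smallskip
Summing and using $M\ge1$ gives $M^*\le(1+5/m)M$. Since $H=2M+\Lambda V\ge2$, expression~\eqref{eq:dev} is again at most $(1+2\sigma)H$.
\end{proof}

\subsection{The queue game}\label{sec:queue}

Lemma~\ref{lem:tree} compares the deviations with the costs \emph{before} waivers. We now make up for every waiver by a penalty on the player who is caught. She must be able to reduce this penalty. Switching at once to a new random tree could increase her other costs greatly, so new trees enter with a tiny weight.

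\begin{tcolorbox}[title={Queue Game $(R,C)$}]
A pure strategy is a sequence of $T$ trees. In the $i$-th tree, every internal node has at most $2\rho Ki$ cut children. Let $w_1,\dots,w_T$ have sum $1$, with $w_{i+1}=(1+\sigma)w_i$. For strategies $(A_1,\dots,A_T)$ and $(B_1,\dots,B_T)$, the costs are
\[
R=\sum_{i,j}w_iw_jH_r(A_i,B_j)+P_r,\qquad
C=\sum_{i,j}w_iw_jH_c(A_i,B_j)+P_c .
\]
The row player's penalty is
\[
P_r=2m^{6D}\sum_{i=1}^T4^{T-i}\cdot\mathbf 1\big[\text{some node of some $B_j$ catches a node of $A_i$}\big],
\]
and $P_c$ is defined symmetrically.
\end{tcolorbox}

Fix a mixed profile $(\x,\y)$, and let $P_r,P_c$ now denote the expected penalties. Define $X$ by drawing a sequence from $\x$ and taking its $i$-th tree with probability $w_i$. Define $Y$ from $\y$ in the same way. As $2\rho KT=K/4$, Section~\ref{sec:tree} applies to $X$ and $Y$.

\begin{lemma}\label{lem:current}
It holds that $R(\x,\y)+C(\x,\y)\ge H+\frac12(P_r+P_c)$.
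\end{lemma}

\begin{proof}
Consider a pure profile. By~\eqref{eq:M}, the weighted amount waived for one player is at most $m^{6D}$. If it is nonzero, her opponent has been caught and pays a penalty of at least $2m^{6D}$. So half of the penalties cover all the waivers. Now take expectations.
\end{proof}

\begin{lemma}\label{lem:shift}
For any edits, with edited distributions $X^*$ and $Y^*$,
\begin{align*}
\opt_r(\y)&\le(1+\sigma)H_r(X^*,Y)+\tfrac14P_r+o(1),\\
\opt_c(\x)&\le(1+\sigma)H_c(X,Y^*)+\tfrac14P_c+o(1),
\end{align*}
where the $o(1)$ terms are uniform over profiles and edits.
\end{lemma}

\begin{proof}
We treat the row player. She draws $(A_1,\dots,A_T)$ from $\x$, edits each $A_i$ to $A_i^*$, and plays
\[
(A_0,A_1^*,\dots,A_{T-1}^*).
\]
Here $A_0$ has independent uniform letters, no cuts, and arbitrary tests and records. This is a legal strategy, because moving back one position allows $2\rho K$ more cuts at each node.

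The weight of each old tree grows by the factor $1+\sigma$. Since costs are nonnegative, the old trees contribute at most $(1+\sigma)H_r(X^*,Y)$ apart from penalties. Whether one of her trees is caught by a given opponent depends only on its letters, which edits preserve. So the old trees incur an expected penalty of at most $P_r/4$.

The new tree has weight $w_1\le(1+\sigma)^{1-T}$, which is smaller than any inverse polynomial in $m$. All costs in the tree game are $m^{O(1)}$, so it contributes $o(1)$ apart from its penalty. By Hoeffding's inequality, a fixed test flags a fixed internal node of $A_0$ with probability at most $e^{-2\rho^2K}=e^{-T^2/32}$. There are at most $K^D$ such nodes, and a pure strategy of the opponent has at most $2TK^D$ tests. The expected penalty for $A_0$ is therefore at most
\[
2m^{6D}\cdot4^T\cdot2TK^{2D}e^{-T^2/32}=o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
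Let $(\x,\y)$ be a $(2-\delta)$-equilibrium, and let $W=R(\x,\y)+C(\x,\y)$. By Lemma~\ref{lem:current}, $W\ge2$. Suppose that the hypothesis of Lemma~\ref{lem:tree} holds. Lemmas~\ref{lem:tree}, \ref{lem:current} and~\ref{lem:shift} give
\begin{align*}
\opt_r(\y)+\opt_c(\x)&\le\frac{(1+\sigma)(1+2\sigma)}2H+\frac{P_r+P_c}4+o(1)\\
&\le\frac{(1+\sigma)(1+2\sigma)}2W+o(1)\;\le\;\frac{1+4\sigma}{2}\,W .
\end{align*}
Adding the two equilibrium conditions and using $\sigma=\delta/8$, we get
\[
W\le(2-\delta)\big(\opt_r(\y)+\opt_c(\x)\big)\le(1-\delta^2/4)\,W,
\]
a contradiction. Hence the empty address is good, and at most $\gamma m/2$ gates fail at the decoded assignment. This assignment consists of conditional means, so it is computable from $\y$ in polynomial time.

A pure strategy has $O(TK^D)$ nodes, each described by $O(u+k\log m)$ bits. Its length is thus $m^{2/D}(\log m)^{O(1)}=O(m^\theta)$. Each entry of $R$ and $C$ is a nonnegative rational, computable from the two strategies in time polynomial in the size of the circuit.
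\end{proof}

\begin{remark}
The proof also has an unconditional consequence. In every $(2-\delta)$-equilibrium, more than $\rho^Du^D\ge\rho^Dm^2$ full addresses are good, while a pure strategy has only $TK^D$ leaves. So for every constant $c$ there are arbitrarily large $n\times n$ cost games in which every $(2-\delta)$-equilibrium has supports larger than $(\log n)^c$. The small-support theorem of~\cite{LMM} therefore has no analogue for any factor below $2$.
\end{remark}

\section{Discussion}

For bimatrix cost games, every factor above $2$ can be achieved in polynomial time. Every constant factor below $2$ is beyond quasi-polynomial time, unless PPAD has subexponential algorithms. Our reduction is not polynomial, because a strategy has to contain a whole tree. We leave open whether finding a $(2-\delta)$-equilibrium is PPAD-complete under polynomial-time reductions.

The additive threshold also remains open. Theorem~\ref{thm:add} shows that it is at most $\frac14$. Our lower bound gives no additive constant, since the costs that matter in it are a vanishing fraction of the largest entry. It would be interesting to see whether a different choice of layers in the Elimination phase improves the additive guarantee further. The Balancing phase needs only a weighted guarantee and a quantitatively continuous output, so it would apply to such variants too.

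\end{document}
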